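\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\pt}{\partial}
\newcommand{\idd}{i\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sharp positivity and the Weil-Petersson completion]{Sharp positivity of the extended curvature current on families of Calabi-Yau manifolds and the Weil-Petersson completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
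For degenerating families of Calabi-Yau $n$-folds, Choi and Schumacher extended the curvature of the relative canonical bundle and the Weil-Petersson form as closed positive currents. We prove a stronger form of positivity, with no assumption on the singular fibers or the discriminant. The Weil-Petersson current has a local potential $\vp$ with $-e^{-\alpha\vp}$ plurisubharmonic for some $\alpha>0$ exactly at the points where its Lelong number vanishes. These form the complement of an analytic set of codimension at least two. At such points every $\alpha<1/n$ can be taken, while $\alpha=1/n$ is always possible if and only if $n\le2$. As an application, the Weil-Petersson metric completion of a moduli space of polarized Calabi-Yau manifolds is homeomorphic to a normal quasi-projective variety, which is Zariski open in the Baily-Borel compactification.
\end{abstract}

\maketitle

\section{Introduction}\label{S:int}

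Extending the Weil-Petersson form across the boundary of a moduli space as a positive current controls its mass, but says little about lengths of paths. For the study of the metric completion one wants to bound the current from below by the gradient of its potential. We determine where such a bound holds for Calabi-Yau manifolds, and with which constant, and we use it to identify the completion.

Throughout, $X$ and $S$ are connected complex manifolds, and $f:X\to S$ is proper, holomorphic and onto. We fix a nowhere dense analytic set $W\subset S$ containing the critical values, and put $S'=S\setminus W$, $X'=f^{-1}(S')$. We assume that $X'$ carries a closed real $(1,1)$-form which is positive on the fibers, and that the fibers $X_s$, $s\in S'$, are connected of dimension $n\ge1$ with $c_1(X_s)_\RR=0$. The volume forms of the Ricci-flat metrics in these K\"ahler classes give a hermitian metric on $K_{X'/S'}$. Its curvature form is
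\begin{equation}\label{E:wp}
\Theta'=f^*\omega^{WP},
\end{equation}
where the Weil-Petersson form is normalized as in \eqref{E:norm} below. Choi and Schumacher \cite[Theorem 1.1, Corollary 1.2]{CS} proved that $\Theta'$ and $\omega^{WP}$ extend as closed positive currents, if $X$ and $S$ are K\"ahler and $f$ is open.

Let $T$ be the null-extension of $\omega^{WP}$, that is, its extension without mass on $W$. We call an exponent $\alpha>0$ \emph{admissible} at $s_0\in S$ if $T=\idd\vp$ near $s_0$ for a plurisubharmonic function $\vp$ such that $-e^{-\alpha\vp}$ is also plurisubharmonic. Since negative plurisubharmonic functions extend across $W$, the last condition is equivalent to
\begin{equation}\label{E:grad}
\omega^{WP}\ge\alpha\, i\pt\vp\wedge\bar\pt\vp\qquad\text{on $S'$, near $s_0$.}
\end{equation}
For fibers with trivial canonical bundle, it says that $\bigl(\int_{X_s}|\Omega|^2\bigr)^\alpha$ is plurisuperharmonic for a suitable normalization of the holomorphic volume form $\Omega$. Positivity of the current is the limiting case $\alpha\to0$.

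\begin{theorem}\label{T:main}
The null-extensions $\Theta$ of $\Theta'$ and $T$ of $\omega^{WP}$ exist as closed positive currents on $X$ and $S$. The set $B$ of points where $T$ has a positive Lelong number is analytic of codimension at least two, and contains no point at which $W$ is a normal crossing divisor. Over $S\setminus B$ we have $\Theta=f^*T$. Moreover:
\begin{itemize}
\item[(i)] If $s_0\in B$, no exponent is admissible at $s_0$.
\item[(ii)] If $s_0\notin B$, there is an integer $0\le d\le n$ such that the potentials of $T$ satisfy
\begin{equation}\label{E:disc}
\vp(\gamma(\tau))=-d\log\log(1/|\tau|)+O(1)\qquad(\tau\to0)
\end{equation}
along every holomorphic disc $\gamma\not\subset W$ with $\gamma(0)=s_0$. Every $\alpha$ with $\alpha d<1$ is admissible at $s_0$, with the same germ of a potential for all of them. No $\alpha$ with $\alpha d>1$ is admissible.
\end{itemize}
\end{theorem}

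In particular, along every fiber over $S\setminus B$ the curvature current $\Theta$ has a potential $\theta=\vp\circ f$ such that $-e^{-\alpha\theta}$ is plurisubharmonic near this fiber for each $\alpha<1/n$. The set $B$ can be non-empty, even under the assumptions of \cite{CS} (Section~\ref{S:ex}). The Brunn-Minkowski inequality suggests the exponent $1/n$ itself. This turns out to be false from dimension three on.

\begin{corollary}\label{C:range}
The exponents that are admissible for all families of fiber dimension $n$, at all points of $S\setminus B$, are exactly
$$
0<\alpha\le 1/n\quad\text{if } n\le2,\qquad\qquad 0<\alpha<1/n\quad\text{if } n\ge3.
$$
\end{corollary}

The existence of the extension, the vanishing of its Lelong numbers at normal crossing points, and \eqref{E:disc} over a curve are familiar consequences of Hodge theory (cf.\ \cite{Wang97,EFM,Kim}). The result closest to ours is Monnee's recent proof \cite{Mon} of Wang's finite distance conjecture \cite{Wang97,Lee}. It gives \eqref{E:grad} at normal crossing points with an unspecified $\alpha>0$. We use the same monodromy invariant vector, see \eqref{E:v}, and the idea of bounding the gradient by its Hodge norm is due to that paper. For threefolds, limits of related norm ratios in strict asymptotic regimes were computed in \cite{BGH}. What is new in Theorem~\ref{T:main} is the optimal exponent, and the exact criterion for an arbitrary discriminant. For the latter we show that the distinguished local potentials on a resolution fit together along a whole fiber. This step is related to the flatness of Hodge line bundles along subvarieties of degree zero in \cite{BFMT}, which is attributed there to ideas of Green, Griffiths and Robles.

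Yau proposed to compactify Calabi-Yau moduli by first taking the Weil-Petersson completion (see \cite[Section 1]{Zhang}), and Wang \cite[Section 7]{Wang03} raised the problem of describing this completion algebraically. Zhang \cite{Zhang} constructed a Gromov-Hausdorff enlargement, exhausted by quasi-projective varieties, whose points are at finite distance. The distance criteria of \cite{Wang97,Mon} concern paths converging to a given boundary point. They do not tell which boundary points have distance zero from each other, and they do not control paths that wander along the boundary. We settle both points in Theorem~\ref{T:compl}: \emph{the Weil-Petersson completion of the moduli space is homeomorphic to a normal quasi-projective variety}. It is the open part of the compactification of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} on which the potential is locally bounded.

\section{Preliminaries}\label{S:prel}

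\subsection{Reduction to a variation of Hodge structure}\label{S:red}
Each $K_{X_s}$ is torsion \cite{Bea}, so $S'$ is the union of the analytic sets $\{s: h^0(K_{X_s}^m)>0\}$. Let $m\geq 1$ be the least integer for which this set is all of $S'$. Then $K^m_{X_s}$ is trivial for all $s\in S'$, and $m$ is the exact order for general $s$. The bidual of $f_*K_{X/S}^m$ is a line bundle. Let $\sigma$ be a frame of it over a ball $U\subset S$. The Ricci-flat volume form of $X_s$ is a fixed multiple of $|\sigma|^{2/m}/\int_{X_s}|\sigma|^{2/m}$. Thus \eqref{E:wp} holds with
\begin{equation}\label{E:norm}
\omega^{WP}=-\idd\log\int_{X_s}|\sigma|^{2/m}.
\end{equation}

The $m$-th roots of $\sigma$ form an unramified covering of $f^{-1}(U\setminus W)$. Its fibers over $U\setminus W$ are connected and have trivial canonical bundle. Their $n$-th cohomology is a \emph{Calabi-Yau variation}. By this we mean a polarized real variation of Hodge structure of weight $n$, with a flat lattice, with types $(p,q)$ satisfying $p,q\ge0$, and with $h^{n,0}=1$. We write the polarization as a flat hermitian form $h$, linear in the first variable, such that the Hodge norm is $\|u\|^2=(-1)^qh(u,u)$ on $V^{n-q,q}$.

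Let $\Omega$ be a local frame of $F^n$ and $H=h(\Omega,\Omega)$. Then $\omega^{WP}=-\idd\log H$. For a tangent vector $\xi$ of type $(1,0)$ we have $\nabla_\xi\Omega=(\pt_\xi\log H)\Omega+\beta$ with $\beta\in V^{n-1,1}$, and
\begin{equation}\label{E:metric}
|\xi|^2_{WP}=\frac{|h(\nabla_\xi\Omega,\Omega)|^2}{H^2}-\frac{h(\nabla_\xi\Omega,\nabla_\xi\Omega)}{H}=\frac{\|\beta\|^2}{H}.
\end{equation}
We also recall that $\|u\|^2$ is plurisubharmonic for a flat section $u$ of any polarized variation. Indeed, its Levi form is $2\|\vartheta_\xi u\|^2+2\|\vartheta_\xi^*u\|^2$, where $\vartheta$ is the Higgs field.

Local monodromies are quasi-unipotent by Borel's lemma \cite[(4.5)]{Sch}, whose proof uses only the lattice and the real polarization. They are unipotent if the monodromy is trivial modulo $3$.

\subsection{Limiting mixed Hodge structures}\label{S:lim}
Consider a Calabi-Yau variation on $\wt S\setminus D$ with unipotent local monodromies, where $D=\sum D_j$ is a simple normal crossing divisor in a manifold $\wt S$. Let $t=(t_1,\dots,t_r)$ be coordinates on a small polydisc centered at $o\in\wt S$, with $D=\{t_1\cdots t_k=0\}$. We allow $k=0$. For $j\le k$ let $N_j$ be the monodromy logarithms on the space $V$ of multivalued flat sections, and put
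$$
t_j=e^{2\pi iz_j},\qquad y_j=\operatorname{Im}z_j,\qquad N(z)=\sum z_jN_j,\qquad N=\sum N_j.
$$
The operators $iN_j$ commute and are self-adjoint for $h$. We use the following results of \cite{Sch,CK,CKS}.

\begin{itemize}
\item[(H1)] The period map is $\Phi=e^{N(z)}F(t)$, where the filtration $F(t)$ is holomorphic on the whole polydisc. For small $t$ the filtration $e^{N(z)}F(0)$ lies in the period domain, and its invariant distance from $\Phi$ tends to $0$ as $t\to0$. This is the nilpotent orbit theorem with Deligne's bound $C\sum_j y_j^{C}e^{-2\pi y_j}$ for the distance \cite[(1.15)]{CKS}, applied with all $r$ coordinates punctured and $N_j=0$ for $j>k$.
\item[(H2)] The weight filtration $\cW$ of $N(y)$, centered at $n$, is the same for all $y\in\RR_{>0}^k$. The pair $(\cW,F(0))$ is a mixed Hodge structure, and the $N_j$ have type $(-1,-1)$. On the primitive part of $\mathrm{Gr}^\cW_{n+e}$, the Hodge decomposition is orthogonal for $h(\,\cdot\,,(iN(y))^e\,\cdot\,)$, and this form is definite of sign $(-1)^{n-p}$ on classes of type $(p,n+e-p)$.
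\item[(H3)] There is a real infinitesimal isometry $\delta$ of $h$, commuting with the $N_j$, such that $(\cW,\hat F)$ is split over $\RR$, where $\hat F=e^{-i\delta}F(0)$. If $V=\bigoplus I^{p,q}$ is the splitting, so that $\overline{I^{p,q}}=I^{q,p}$, then $\delta$ strictly lowers both $p$ and $q$. The filtrations $\hat\Phi=e^{N(z)}\hat F$ form a polarized variation on all of $\{y\in\RR^k_{>0}\}$. See \cite[(2.20), (3.12)]{CKS}.
\end{itemize}

Let $a(t)$ be a holomorphic frame of $F^n(t)$. The sections $\Omega=e^{N(z)}a(t)$ are the frames of the canonical extension $\cL$ of the Hodge line bundle to $\wt S$. From now on $H=h(\Omega,\Omega)$ refers to such a frame.

The vector $\hat a=e^{-i\delta}a(0)$ spans $\hat F^n=I^{n,d}$ for some $d=d(o)\in\{0,\dots,n\}$. We have $I^{p,q}=0$ unless $0\le p,q\le n$. The operator $N(y)^d$ maps $I^{n,d}$ isomorphically onto $I^{n-d,0}$. Since $h^{0,n}=1$, this is the only non-zero space $I^{p,0}$. It is annihilated by $\delta$ and by all $N_j$, and it is spanned by
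\begin{equation}\label{E:v}
v=v_o:=(iN)^d\hat a=(iN)^da(0).
\end{equation}
Furthermore
\begin{equation}\label{E:zero}
N^{d+1}a(0)=0,\qquad \cW_{n-d-1}\cap F^{n-d-1}(0)=e^{i\delta}I^{n-d-1,0}=0.
\end{equation}
The period $\lambda_o:=h(\Omega,v)=h(a(t),v)$ is holomorphic on the polydisc, and $\lambda_o(o)=h(\hat a,v)>0$. Comparing types, we see that
$$
P(y):=h(e^{N(z)}\hat a,e^{N(z)}\hat a)=\frac{2^d}{d!}\,h\bigl(\hat a,(iN(y))^d\hat a\bigr)
$$
is a homogeneous polynomial of degree $d$. It is positive on $\RR^k_{>0}$.

\section{Sharp positivity of the extended current}\label{S:main}

We first prove the gradient estimate at a single point of $\wt S$. Then we study how $v_o$ depends on $o$, in order to glue the resulting potentials along a compact analytic set. Theorem~\ref{T:main} follows by descent from a resolution.

\subsection{The estimate at a normal crossing point}
Let $v^{p,q}$ be the Hodge components of $v$ with respect to $\Phi$. We consider the potential
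$$
\vp_o:=\log\|v^{n,0}\|^2=\log|\lambda_o|^2-\log H
$$
of $\omega^{WP}$, and the function $\kappa:=\|v^{n-1,1}\|^2/\|v^{n,0}\|^2$.

\begin{proposition}\label{P:local}
Near $o$ we have $|\pt_\xi\vp_o|^2\le\kappa\,|\xi|^2_{WP}$ on $\wt S\setminus D$. As $t\to0$,
$$
\kappa\to d\qquad\text{and}\qquad H/P(y)\to1.
$$
The polynomial $P$ is non-decreasing in each variable on $\RR_{>0}^k$. If $d=n\le2$, then $\kappa\equiv n$.
\end{proposition}

\begin{proof}
The frame $\Omega_0=\Omega/\lambda_o$ satisfies $\|\Omega_0\|^2=e^{-\vp_o}$ and $h(\Omega_0,v)=1$. Pairing $\nabla_\xi\Omega_0=-(\pt_\xi\vp_o)\Omega_0+\beta$ with the flat vector $v$ gives $\pt_\xi\vp_o=h(\beta,v^{n-1,1})$. The first claim follows from the Cauchy-Schwarz inequality and \eqref{E:metric}.

Next we compute in the model $\hat\Phi$. For an element of $V$ or $\operatorname{End}V$ annihilated by all $N_j$, the norms of the Hodge components for $\hat\Phi$ depend only on $y$. We write $\|\cdot\|_y$ for these norms, and take $z=iy$. Identify the span of the vectors $N(y)^j\hat a$ with the binary forms of degree $d$ in $e_1,e_2$, in such a way that $\hat a=e_1^d$ and $N(y)=e_2\,\pt/\pt e_1$. Then $e_1^{d-j}e_2^j\in I^{n-j,d-j}$. With $e_\pm=e_1\pm ie_2$ it follows that
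$$
e_+^{d-q}e_-^q\in e^{iN(y)}\hat F^{n-q}\cap e^{-iN(y)}\overline{\hat F^q},
$$
so this vector has type $(n-q,q)$.

On this span, $h$ is determined by the self-adjointness of $iN(y)$ and by the numbers $h(\hat a,(iN(y))^j\hat a)$, which vanish for $j\ne d$. Hence it is a positive multiple of the $d$-th symmetric power of the form with $h(e_\pm,e_\pm)=\pm1$ and $h(e_+,e_-)=0$. So $\|e_+^{d-q}e_-^q\|^2$ is proportional to $\binom dq^{-1}$. Since $v$ is a multiple of $(e_+-e_-)^d$, we obtain for its components in the model
\begin{equation}\label{E:binom}
\|v^{n-q,q}\|_y^2=2^{-d}\binom dq\|v\|_y^2,\qquad \|v^{n,0}\|_y^2=\frac{\lambda_o(o)^2}{P(y)}.
\end{equation}

It remains to compare $\hat\Phi$ with $\Phi$, uniformly in the ratios of the $y_j$. Let $\Gamma$ act on $I^{p,q}$ by $p+q-n$. For $R>0$, the real isometry $R^{-\Gamma/2}$ maps $e^{iN(y)}\hat F$ to $e^{iN(Ry)}\hat F$. Let $u$ in $V$ or $\operatorname{End}V$ be annihilated by all $N_j$ and have $\Gamma$-weight $-l\le0$. Then $\chi(y)=\|u\|_y^2$ is homogeneous of degree $-l$. It is convex, being plurisubharmonic in $z$. Letting $R\to\infty$ in
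$$
\chi\bigl((1-R^{-1})y+y'\bigr)\le(1-R^{-1})\chi(y)+R^{-1}\chi(Ry'),\qquad y,y'\in\RR^k_{>0},
$$
we see that $\chi$ is non-increasing in each variable.

For $u=v$ this gives the monotonicity of $P$, by \eqref{E:binom}. Applied to the weight components of $\delta$, for which $l\ge2$, it gives $\|\delta\|_y\le C/\min_jy_j$. So the distance between $\hat\Phi$ and $e^{i\delta}\hat\Phi=e^{N(z)}F(0)$ tends to $0$ as $t\to0$. By (H1), so does the distance between $\hat\Phi$ and $\Phi$. As the period domain is homogeneous, the ratio of the two Hodge norms tends to $1$, and the differences of the Hodge projections tend to $0$ in the operator norm. Both limits now follow from \eqref{E:binom}.

If $d=n$, then $v$ spans the real line $I^{0,0}$, so $\|v^{0,n}\|=\|v^{n,0}\|$. For $n=1$ this says that $\kappa=1$. For $n=2$ the relation $h(v,v)=0$ gives $\kappa=2$.
\end{proof}

In particular $C^{-1}\le H\le C(1+|y|)^n$ near $o$. Therefore $-\log H$ extends across $D$ as a plurisubharmonic function with zero Lelong numbers. We denote by $\wt T=-\idd\log H$ the resulting closed positive current on $\wt S$. It has no mass on $D$.

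\subsection{The metrics on the strata}
Let $D_I=\bigcap_{j\in I}D_j$ and $D_I^\circ=D_I\setminus\bigcup_{j\notin I}D_j$, with $D_\emptyset=\wt S$. In the chart at $o$, all indices $j$ below are at most $k$. For $w\in D_I^\circ$, the constructions of Section~\ref{S:lim} apply at $w$, with $N$ and $a(0)$ replaced by
$$
N_I=\sum_{j\in I}N_j\qquad\text{and}\qquad b(w)=\exp\Bigl(\sum_{j\notin I}z_jN_j\Bigr)a(w).
$$
They give an integer $d(w)$, a vector $v_w=(iN_I)^{d(w)}b(w)$, and a number
$$
H_I(w):=h(b(w),v_w)>0.
$$
A change of coordinates multiplies $b(w)$ by some $\exp(\sum_{j\in I}c_jN_j)$, which affects neither $v_w$ nor $H_I(w)$. Thus $H_I$ defines a hermitian metric on $\cL|_{D_I^\circ}$.

\begin{proposition}\label{P:strata}
\begin{itemize}
\item[(i)] Near $o$, the function $d(w)$ has a constant value $d_I\le d(o)$ on $D_I^\circ$. For $I\subsetneq\{1,\dots,k\}$ we have there
\begin{equation}\label{E:HI}
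C^{-1}\bigl(\min_{j\notin I}y_j\bigr)^{d(o)-d_I}\le H_I\le C\bigl(\max_{j\notin I}y_j\bigr)^n.
\end{equation}
\item[(ii)] The form $\omega_I=-\idd\log H_I$ on $D_I^\circ$ is semi-positive. Its kernel consists of the vectors $\xi$ with $\pt_\xi v_w\in\CC v_w$. If $H_I$ is constant on a holomorphic disc in $D_I^\circ$, then so is $v_w$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Replace the coordinates $t_j=0$, $j\in I$, of $w$ by $e^{-2\pi R}$, and let $R\to\infty$. Proposition~\ref{P:local} at $w$ gives $H\sim H_I(w)(2R)^{d(w)}/d(w)!$. By the same proposition at $o$, the function $H$ is uniformly comparable to $P(R,\dots,R,y'')$, where $y''=(y_j)_{j\notin I}$. Since $P$ is monotone and homogeneous, changing $y''$ changes this expression by a factor which is bounded above and below as $R\to\infty$. So its degree $d_I$ in $R$ does not depend on $y''$. Its leading coefficient is positive, monotone, and homogeneous of degree $d(o)-d_I$ in $y''$. This proves (i).

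(ii) Put $e=d_I$ and $h_I(u,u')=h(u,(iN_I)^eu')$, so that $H_I=h_I(b,b)$. Write $\pt_\xi b=cb+\beta$ with $c=\pt_\xi\log H_I$. Then $h_I(\beta,b)=0$, and the Levi form of $-\log H_I$ at $\xi$ is $-h_I(\beta,\beta)/H_I$.

Consider the limiting mixed Hodge structure at $w$. Griffiths transversality gives $\beta\in F^{n-1}$. Differentiating $N_I^{e+1}b=0$ gives $\beta\in\ker N_I^{e+1}\subset\cW_{n+e}$. So $\beta$ defines a primitive class in $\mathrm{Gr}^\cW_{n+e}$. This class is orthogonal to $F^n$, hence of type $(n-1,e+1)$. By (H2) we get $h_I(\beta,\beta)\le0$, with equality only if $\beta\in\cW_{n+e-1}$. In that case $N_I^e\beta=0$ by \eqref{E:zero}. Thus $\xi\in\ker\omega_I$ if and only if $N_I^e\beta=0$.

The remaining claims follow from $\pt_\xi v_w=cv_w+(iN_I)^e\beta$, because the last term is $h$-orthogonal to $b$, while $v_w$ is not.
\end{proof}

\subsection{Gluing of the potentials}

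\begin{proposition}\label{P:glue}
Let $Z\subset\wt S$ be a compact, connected analytic set, and suppose that $\wt T=\idd\vp_0$ on a neighborhood of $Z$. Then $d(o)$ has a constant value $d$ on $Z$. There is a holomorphic function $\lambda$ near $Z$ whose germ at each $o\in Z$ is $\lambda_o/\lambda_o(o)$, the frames of $\cL$ being normalized by $H=e^{-\vp_0}$. For every $\varepsilon>0$, the potential $\vp=\vp_0+\log|\lambda|^2$ satisfies
\begin{equation}\label{E:glue}
|\pt_\xi\vp|^2\le(d+\varepsilon)|\xi|^2_{WP}
\end{equation}
outside $D$ on some neighborhood of $Z$. If $d=n\le2$, one can take $\varepsilon=0$.
\end{proposition}

\begin{proof}
Local frames with $H=e^{-\vp_0}$ exist, and they are unique up to constants of modulus one. With these frames, $-\log H_I$ is a well-defined plurisubharmonic function on $D_I^\circ$ near $Z$. It is bounded from above by \eqref{E:HI}. Take an irreducible component of $Z\cap D_I$ which meets $D_I^\circ$. The function extends plurisubharmonically to a resolution of this compact set, so it is constant on it. By Proposition~\ref{P:strata}(ii),
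\begin{equation}\label{E:const}
H_I\text{ and each branch of }v_w\text{ are locally constant on }Z\cap D_I^\circ.
\end{equation}

Fix $o\in Z$, and a neighborhood in which all irreducible components of all the sets $Z\cap D_I$ pass through $o$. Let $A$ be such a component for which $A^\circ=A\cap D_I^\circ$ is not empty. Then $A^\circ$ is connected and dense in $A$. Since $H_I$ is constant on $A^\circ$, Proposition~\ref{P:strata}(i) forces $d_I=d(o)$. Hence $d(\cdot)$ is locally constant on $Z$, and so it is constant.

We claim that $v_w=cv_o$ on $A^\circ$ for a constant $c\ne0$. Choose a holomorphic disc $\gamma$ in $A$ with $\gamma(0)=o$ and $\gamma(\tau)\in A^\circ$ for $\tau\ne0$. Along it, $z_j=m_j\log\tau/2\pi i+u_j(\tau)$ for $j\notin I$, with $u_j$ holomorphic. On the universal cover of the punctured disc, $v_w$ has a constant value $v'\neq 0$. By the definition of $v_w$,
$$
\exp\Bigl(\sum_{j\notin I}u_j(\tau)N_j\Bigr)(iN_I)^da(\gamma(\tau))=\exp\Bigl(-\frac{\log\tau}{2\pi i}\sum_{j\notin I}m_jN_j\Bigr)v'.
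$$
The left side is holomorphic at $\tau=0$, and the right side is a polynomial in $\log\tau$. So both are equal to $v'$. Now $N_I^da(0)=e^{i\delta}N_I^d\hat a$ lies in $I^{n-d,0}=\CC v_o$, and setting $\tau=0$ gives $v'\in\CC v_o$. As $v_o$ is invariant under the monodromy of the chart, the claim follows from \eqref{E:const}.

For $w\in A^\circ$ we therefore have $\lambda_w=\bar c\lambda_o$ as germs at $w$. In particular $\lambda_o(w)=H_I(w)/\bar c$ is constant on $A^\circ$, and by continuity it equals $\lambda_o(o)$. Thus the germ of $\lambda_o/\lambda_o(o)$ at any nearby $w\in Z$ is $\lambda_w/\lambda_w(w)$. These germs form a section of $\cO_{\wt S}$ over the compact set $Z$, which extends to a neighborhood.

Finally, $\vp-\vp_o$ is constant near each $o\in Z$. So \eqref{E:glue} and the last statement follow from Proposition~\ref{P:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
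Let $U$ be a small ball around $s_0$, and take the variation on $U\setminus W$ from Section~\ref{S:red}. The kernel of its monodromy modulo $3$ defines a finite Galois covering of $U\setminus W$. By the Grauert-Remmert theorem it extends to a finite map $\pi:Y\to U$ with $Y$ normal. Shrinking $U$ and passing to a component, we may assume that $\pi^{-1}(s_0)$ is one point. Let $g:\wt S\to Y$ be a resolution, isomorphic over $U\setminus W$, such that $D=\mu^{-1}(W)$ is a simple normal crossing divisor, where $\mu=\pi\circ g$. The local monodromies on $\wt S$ are unipotent, and $Z=\mu^{-1}(s_0)$ is connected.

The closed positive current $\mu_*\wt T/\deg\mu$ extends $\omega^{WP}$ and has no mass on $W$. So $T$ exists. Since $f$ is surjective, $f^*T$ is defined by pulling back potentials. Then $\Theta=\mathbf 1_{X'}f^*T$ is closed and positive by the Skoda-El Mir theorem.

Let $\vp_0$ be a potential of $T$ on $U$. By the support theorem, $\mu^*T=\wt T+[E]$ with an effective real divisor $E$ supported on $D$. For a generically finite map, Lelong numbers satisfy
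$$
\nu(\vp_0,\mu(o))\le\nu(\vp_0\circ\mu,o)\le C_o\,\nu(\vp_0,\mu(o)),
$$
the second inequality being a theorem of Favre \cite{Fav} and Kiselman \cite{Kis}. Hence $B\cap U=\mu(\operatorname{Supp}E)$ is analytic.

If $W$ is a normal crossing divisor at a point, we can achieve unipotent monodromy there by a covering $t_j\mapsto t_j^l$ of a polydisc. The average of a potential of $\wt T$ over the covering group descends to a plurisubharmonic function with zero Lelong numbers, which is then a potential of $T$. So this point is not in $B$. As $B\subset W$, it follows that $\operatorname{codim}B\ge2$.

Assume that $s_0\notin B$. Then $E$ does not meet $Z$, and Proposition~\ref{P:glue} applies to $\vp_0\circ\mu$. Since $Y$ is normal, $\lambda$ descends to $Y$. The Galois average of $\log|\lambda|^2$ descends to a pluriharmonic function $u$ near $s_0$. Inequality \eqref{E:glue} is preserved under averaging, so it holds for $\vp=\vp_0+u$ near $s_0$. Thus every $\alpha$ with $\alpha d<1$ is admissible. A disc $\gamma$ as in (ii) lifts to $\wt S$ after a ramified base change. Along the lift all $y_j$ are comparable to $\log(1/|\tau|)$, and $H\sim P(y)$ gives \eqref{E:disc}.

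Conversely, let $s_0$ be any point, and let $-e^{-\alpha\vp}$ be plurisubharmonic near $s_0$. Its maximum over the ball of radius $\rho$ is convex in $\log\rho$, so it is at least $-C\log(1/\rho)$ for small $\rho$. Therefore
$$
\max_{|s-s_0|\le\rho}\vp\ge-\frac1\alpha\log\log(1/\rho)-C.
$$
This gives $\nu(\vp,s_0)=0$, which proves (i). The same inequality for $\vp\circ\gamma$, compared with \eqref{E:disc}, gives $\alpha d\le1$. Applied to $\vp\circ f$, it shows that $f^*T$ has zero Lelong numbers over $S\setminus B$. So $f^*T$ has no mass on $f^{-1}(W\setminus B)$, and $\Theta=f^*T$ over $S\setminus B$.
\end{proof}

\subsection{The limiting exponent and the exceptional set}\label{S:ex}

\begin{proof}[Proof of Corollary~\ref{C:range}]
Exponents $\alpha<1/n$ are covered by Theorem~\ref{T:main}, and so is $\alpha=1/n$ if $d<n$. If $d=n\le2$, the proof above works with $\varepsilon=0$. The $n$-th fiber power of the Tate curve has $d=n$, which excludes $\alpha>1/n$.

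Let $n\ge3$, and consider the quintics $s\sum_{j=0}^4x_j^5=x_0\cdots x_4$ for small $|s|$. Their holomorphic forms have the same norm as those of the mirror quintics, up to a constant. By the period computation of \cite{CdGP}, there are a holomorphic function $Q(s)$ vanishing at $0$ (the mirror map) and a frame such that
$$
H=\frac{20}{3}y^3+\frac{50\,\zeta(3)}{\pi^3}+O(e^{-y}),\qquad y=-\frac1{2\pi}\log|Q(s)|.
$$
Take the fiber product with $n-3$ copies of the Tate curve $\CC^*/Q(s)^{\mathbb Z}$, and resolve the singularities over $s=0$. For this family we have, up to a constant factor, $H=y^n+cy^{n-3}+O(e^{-y/2})$ with $c>0$.

Any potential $\vp$ of $T$ differs from $-\log H$ by a function which is harmonic at $0$. Hence, after adding a constant to $\vp$,
$$
e^{-\vp/n}=y+\frac cn\,y^{-2}+O(y^{-5}).
$$
If this function were superharmonic, its mean over the circles $\{y=\mathrm{const}\}$, in a coordinate which is a root of $Q$, would be concave in $y$. Subtracting $y$, we would get a positive concave function on a half-line which tends to $0$ at infinity. This is impossible.
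\end{proof}

To see that $B$ can be non-empty, take the Weierstrass family $x_2^2=x_1^3+s_1x_1+s_2$ over $\CC^2$. It is flat and projective, with smooth total space. The function $\vp=-\log\int_{X_s}|dx_1/x_2|^2$ is locally bounded from above at the nodal fibers and has only $\log\log$ singularities there, so it extends as a potential of $T$. It satisfies $\vp(\tau^4s_1,\tau^6s_2)=\vp(s)+\log|\tau|^2$. Hence $\vp\le\frac13\log|s|+C$ near $0$, and $B=\{0\}$.

\section{Application to projective moduli spaces}\label{S:proj}

\subsection{The Baily-Borel compactification}
Let $M$ be a connected component of the coarse moduli space of polarized Calabi-Yau manifolds, now assumed to be projective with trivial canonical bundle. It is a normal quasi-projective variety, on which $\omega^{WP}$ is an orbifold K\"ahler metric. We denote by $\widehat M$ its completion for the length distance $\dist_{WP}$. We need the following theorem of Bakker, Filipazzi, Mauri and Tsimerman.

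\begin{theorem}[{\cite[Theorem 1.7, Corollary 1.8]{BFMT}}]\label{T:BB}
There is a normal projective compactification $\overline M$ of $M$ to which some power, say the $l$-th, of the Hodge bundle extends as a very ample line bundle $\cO(1)$, with the following property. For an algebraic family over the complement of a simple normal crossing divisor in a smooth variety $\wt S$, with unipotent local monodromies, the moduli map extends to a morphism $\mu:\wt S\to\overline M$, and $\mu^*\cO(1)=\cL^l$.
\end{theorem}

For a local frame $\sigma$ of $\cO(1)$ put $\psi=\frac1l\log(\|\sigma\|^2/|\sigma|^2_{FS})$, using the Hodge norm and a Fubini-Study norm. This is a continuous function on $M$, and $\omega^{WP}=\frac1l\omega_{FS}-\idd\psi$. Let $M^\fin$ be the set of points of $\overline M$ near which $\psi$ is bounded.

\subsection{The Weil-Petersson completion}

\begin{theorem}\label{T:compl}
The set $M^\fin$ is Zariski open in $\overline M$, and the identity of $M$ extends to a homeomorphism $\widehat M\to M^\fin$. For a fixed point $x_0\in M$ there are constants $C,C'>0$ such that
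\begin{equation}\label{E:dist}
C^{-1}\psi-C'\le\dist_{WP}(x_0,\cdot\,)\le C\psi+C'\qquad\text{on }M.
\end{equation}
Closed bounded subsets of $\widehat M$ are compact.
\end{theorem}

Take a finite cover of the moduli stack by a scheme, add a level $3$ structure, compactify and resolve. This gives a family as in Theorem~\ref{T:BB}, where $\wt S$ is projective and connected, and $\mu$ is surjective and generically finite. Let $M_0\subset M$ be a smooth, dense Zariski open set, disjoint from $\mu(D)$, over which $\mu$ is an unramified covering. Distances between points of $M_0$ can be computed with paths in $M_0$, and these lift to paths of the same length in $\wt S\setminus D$.

Let $\mu=\pi\circ g$ be the Stein factorization, so that $g:\wt S\to Y$ is birational and $Y$ is normal. A local frame $\sigma$ of $\cO(1)$ gives a potential $\vp_0=-\frac1l\log\|\sigma\|^2$ of $\wt T$ near a fiber $g^{-1}(x)$. So Proposition~\ref{P:glue} applies at \emph{every} $x\in Y$. We denote the functions it provides by $\lambda^x$ and $\vp^x$. The function $\lambda^x$ descends to a neighborhood of $x$, and $\vp^x+\psi\circ\mu$ is bounded near the fiber.

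The difference $\psi\circ\mu-\log H$ is smooth across $D$. By Proposition~\ref{P:local}, $\psi\circ\mu$ is bounded near $o$ if $d(o)=0$, and tends to $+\infty$ at $o$ otherwise. The set $D^\infty=\{o:d(o)\ge1\}$ is a union of components of $D$. Indeed, if $d(o)\ge1$, then $P$ depends on some $y_j$, so $d_{\{j\}}\ge1$, and $d\ge1$ on all of $D_j$ by Proposition~\ref{P:strata}(i).

Since $\overline M$ is normal, each of its points has arbitrarily small neighborhoods $U$ with $U\cap M_0$ connected. The values of $\psi$ on such a set form an interval. So a fiber of $\mu$ cannot have one connected component with $d=0$ and another with $d\ge1$. It follows that
\begin{equation}\label{E:fin}
\mu^{-1}(M^\fin)=\wt S\setminus D^\infty,\qquad \psi\to+\infty\ \text{ at }\ \overline M\setminus M^\fin=\mu(D^\infty).
\end{equation}
In particular $M^\fin$ is Zariski open. The main step is to show that the metric separates the points of $Y$, including those at infinity. We fix any distance on $Y$ that induces its topology.

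\begin{proposition}\label{P:sep}
If $\gamma_\nu$ are paths in $\wt S\setminus D$ whose Weil-Petersson lengths tend to $0$, then the diameters of the sets $g(\gamma_\nu)$ tend to $0$.
\end{proposition}

\begin{proof}
Call a compact set $K\subset Y$ with more than one point \emph{null} if it is the Hausdorff limit of $g(\gamma_\nu)$ for such a sequence. We have to show that there are no null sets. A null set $K$ is connected and has the following two properties.
\begin{itemize}
\item[(a)] Each $x\in K$ lies in arbitrarily small null subsets of $K$.
\item[(b)] If $u$ is continuous near $K$, and $u\circ g$ has bounded Weil-Petersson gradient outside $D$, then $u$ is constant on $K$.
\end{itemize}
Property (b) is immediate. For (a), follow the paths from points whose images converge to $x$ until they first reach a small sphere around $x$, and pass to a subsequence.

Suppose that null sets exist, and let $Y_1\subset Y$ be a minimal Zariski closed set containing one. By (a) and minimality, every non-empty Zariski open subset of $Y_1$ contains a null set. So $Y_1$ is irreducible and of positive dimension. Choose an irreducible subvariety $A\subset\wt S$ which maps onto $Y_1$ and has the same dimension. There is a smooth, dense Zariski open set $Y_1^\circ\subset Y_1$ such that $A^\circ=A\cap g^{-1}(Y_1^\circ)$ is an unramified covering of $Y_1^\circ$, is immersed by $\mu$, and lies in one stratum $D_I^\circ$.

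We claim that, after shrinking $Y_1^\circ$, the form $\omega_I$ is positive definite on $A^\circ$. Define $\psi_I$ on $D_I^\circ$ like $\psi$, with the metric $H_I$ in place of $H$, so that $\omega_I=\frac1l\mu^*\omega_{FS}-\idd\psi_I$. Take a non-zero section $\sigma$ of some $\pi^*\cO(e)|_{Y_1}$ which vanishes on $Y_1\setminus Y_1^\circ$. For $j\notin I$ it vanishes on $A\cap D_j$. So locally on $A$, its norm is bounded by a constant times a positive power of $|t_j|$. By the upper bound in \eqref{E:HI}, the function
$$
\log|\sigma|^2_{FS}+(e+1)l\,\psi_I
$$
tends to $-\infty$ at $A\setminus A^\circ$. At a point where it attains its maximum, we get $(e+1)l\,\omega_I\ge\mu^*\omega_{FS}>0$ on the tangent space of $A^\circ$.

Positive definiteness is moreover a Zariski open condition. Indeed, the canonical extension of the flat bundle, its logarithmic connection and its subbundle $\cL$ are algebraic by GAGA. On $D_I^\circ$, the common kernel of the residues along the $D_j$, $j\in I$, inherits an algebraic connection. The lines $\CC v_w$ form an algebraic subbundle of it, namely the image of $\cL$ under the $d_I$-th power of the sum of these residues. By Proposition~\ref{P:strata}(ii), $\ker\omega_I$ is the kernel of the second fundamental form of this subbundle. This proves the claim.

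Let $K\subset Y_1^\circ$ be null and $x_1\in K$. By (a) we may take $K$ so small that $\vp^{x_1}$ is defined and has bounded gradient over a neighborhood of $K$. We may also identify a neighborhood of $K$ in $Y_1^\circ$ with a ball in $A^\circ$, and use one potential $\vp_0$ and one normalized frame there. Put $G(x,x')=h(b(x),v_{x'})$. This function is hermitian and holomorphic in $x$, and $G(x,x)=H_I(x)$. For $x'\in K$, Proposition~\ref{P:glue} shows that $\lambda^{x'}(x)=G(x,x')/G(x',x')$ for $x\in Y_1^\circ$ near $x'$.

Let $x_2$ be a point where $u(x)=\log\bigl(|G(x,x_1)|^2/G(x,x)\bigr)$ attains its maximum on $K$. Near $x_2$, the continuous function $\log|\lambda^{x_1}/\lambda^{x_2}|^2=\vp^{x_1}-\vp^{x_2}$ has bounded gradient. By (a) and (b), it is constant on a small null set $K'\subset K$ through $x_2$. For $x\in K'$ this means that
$$
u(x)-u(x_2)=\log\frac{|G(x,x_2)|^2}{G(x,x)\,G(x_2,x_2)}.
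$$
The right side is Calabi's diastasis \cite{Cal} of $\omega_I$. Its Taylor expansion at $x_2$ is $|x-x_2|^2_{\omega_I}+O(|x-x_2|^3)$, so it is positive for $x\ne x_2$ close to $x_2$. This contradicts the choice of $x_2$.
\end{proof}

\begin{proposition}\label{P:cont}
The inclusion $M_0\subset\widehat M$ extends to a continuous map $M^\fin\to\widehat M$.
\end{proposition}

\begin{proof}
Let $d(o)=0$. For $w$ near $o$ we have $d(w)=0$, so $b(w)=v_w$. Thus $N_ja$ vanishes on $D_j$, and $\eta=da+\sum N_ja\,dz_j$ is a holomorphic $V$-valued form on the whole polydisc. We have $\nabla\Omega=e^{N(z)}\eta$ and $h(e^{N(z)}u,e^{N(z)}u')=h(e^{2iN(y)}u,u')$. Since $H$ is bounded from below, \eqref{E:metric} gives
\begin{equation}\label{E:upper}
|\xi|_{WP}\le C(1+|y|)^n|\eta(\xi)|.
\end{equation}
Any point of the polydisc of radius $\varepsilon$ outside $D$ can be joined by a straight segment, radial in each coordinate, to the torus $\{|t_j|=\varepsilon\ (j\le k),\ t_j=0\ (j>k)\}$. By \eqref{E:upper}, the length of this segment and the diameter of the torus are $O(\varepsilon|\log\varepsilon|^n)$. Hence the moduli map extends continuously to $\hat\mu:\wt S\setminus D^\infty\to\widehat M$.

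Let $Z\subset\wt S\setminus D^\infty$ be a fiber of $g$, and normalize the frames as in Proposition~\ref{P:glue}. By \eqref{E:const}, $b$ is locally constant on $Z\cap D_I^\circ$. So $\eta$ vanishes along any smooth arc in this set. Take such a compact arc in a chart, and move it off $D$ by setting $t_j=\varepsilon$ for $j\in I$. By \eqref{E:upper}, the new arc has length $O(\varepsilon|\log\varepsilon|^n)$. Thus $\hat\mu$ is constant on the original arc. It follows that $\hat\mu$ is constant on a dense open part of each irreducible component of $Z$, hence on $Z$.

For $x\in M^\fin$ the set $\hat\mu(\mu^{-1}(x))$ is therefore finite. If $U$ is a small neighborhood of $x$, then $U\cap M_0$ lies arbitrarily close to this finite set and accumulates at each of its points. As $U\cap M_0$ can be taken connected, the set is a single point. By \eqref{E:fin} and the properness of $\mu$, the map $\hat\mu$ descends to a continuous map on $M^\fin$.
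\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compl}]
Cover $Y$ by finitely many open sets, over each of which some $\vp^x$ has bounded gradient and $\vp^x+\psi\circ\mu$ is bounded. By Proposition~\ref{P:sep}, there is $\varepsilon_0>0$ such that every path of length at most $\varepsilon_0$ lies over one of these sets. The oscillation of $\psi\circ\mu$ along such a path is uniformly bounded. Subdividing an arbitrary path, we obtain the first inequality in \eqref{E:dist}.

By Proposition~\ref{P:sep} again, the inclusion $M_0\to\overline M$ is uniformly continuous for $\dist_{WP}$, so it extends continuously to $\widehat M$. Its image lies in $M^\fin$, by \eqref{E:fin} and the inequality just proved. This map and the map of Proposition~\ref{P:cont} are inverse to each other on the dense set $M_0$, hence everywhere. So $\widehat M$ is homeomorphic to $M^\fin$. By the same inequality, bounded sets are relatively compact in $M^\fin$.

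For the second inequality in \eqref{E:dist}, cover $\wt S$ by finitely many small charts. In each of them $\omega^{WP}$ is bounded by a multiple of the Poincar\'e metric, by the Schwarz lemma for period maps \cite{Sch}. For $D_j\subset D^\infty$, the monotonicity of $P$ and $d_{\{j\}}\ge1$ give $H\ge y_j/C$. Starting from a given point, decrease these $y_j$ to a fixed value. The resulting path has length at most $C\sum_{D_j\subset D^\infty}\log y_j$, which is bounded by $C\,\psi\circ\mu+C'$ after enlarging the constants. It ends in a fixed compact subset of $\wt S\setminus D^\infty$, whose image under $\hat\mu$ is bounded.
\end{proof}

\end{document}
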